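\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rKh}{\widetilde{Kh}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\dmin}{\delta_{\min}}
\newcommand{\dmax}{\delta_{\max}}

\begin{document}

\title{On the Khovanov width of torus knots and algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduced Khovanov homology of a knot occupies a strip of diagonals in the plane of its two gradings, and the number of diagonals in this strip is the Khovanov width. For torus knots the width has been known only in special families. We determine it for every torus knot, and more generally for every algebraic knot, over the integers and over any field. It equals $1+\sum\lfloor (m-1)^2/4\rfloor$, where $m$ runs over the multiplicity sequence of the singularity, and it agrees with the knot Floer width. A recursion for the width and a corresponding bound for torus links are also given.
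\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Khovanov homology assigns to an oriented link $L\subset S^3$ bigraded groups $Kh^{i,j}(L)$ that categorify the Jones polynomial (cf. \cite{kh1}). It has a reduced version $\rKh^{i,j}(L)$ (cf. \cite{kh2}). Both are defined combinatorially, but they are hard to compute for infinite families. The torus knots $T(p,q)$ have been a test case since the early days of the subject.

A basic measure of the size of these groups is the range of the diagonal grading $\delta=j-2i$. Let $R$ be $\Z$ or a field, and let $\dmin(L;R)$ and $\dmax(L;R)$ be the least and greatest values of $\delta$ in which $\rKh(L;R)$ is nonzero. The \emph{Khovanov width} is
$$w_{Kh}(L;R)=\tfrac12\big(\dmax(L;R)-\dmin(L;R)\big)+1.$$
The knot Floer width $w_{HF}(K)$ of a knot is one more than the range of $A-M$ on $\widehat{HFK}(K)$, where $A$ and $M$ are the Alexander and Maslov gradings.

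Each width is at most the Turaev genus plus one. For Khovanov homology this is due to Manturov \cite{man} and to Champanerkar, Kofman, and Stoltzfus \cite{cks}, and for knot Floer homology it is due to Lowrance \cite{low}. When $p$ and $q$ are large, the usual diagram of $T(p,q)$ gives an upper bound of about $pq/2$ in this way, while the known lower bounds are about $pq/4$. We find the exact value.

\begin{theorem}
\label{torus} Let $p$ and $q$ be coprime positive integers. Cut a $p\times q$ rectangle into squares by the Euclidean algorithm, and let $m_1,\dots,m_N$ be their side lengths. Then, over $\Z$ and over every field,
$$w_{Kh}(T(p,q))=1+\sum_{k=1}^N\left\lfloor\frac{(m_k-1)^2}{4}\right\rfloor.$$
\end{theorem}

An \emph{algebraic knot} is the link of an irreducible complex plane curve singularity. The numbers $m_k$ above form the multiplicity sequence of the singularity $x^p=y^q$, so Theorem \ref{torus} is a case of our main result.

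\begin{theorem}
\label{main} Let $K$ be an algebraic knot with multiplicity sequence $m_1,\dots,m_N$, and let $R$ be $\Z$ or a field. Then
$$\dmin(K;R)=\sum_k\left\lfloor\frac{m_k^2}{2}\right\rfloor,\qquad \dmax(K;R)=\sum_k m_k(m_k-1),$$
and
$$w_{Kh}(K;R)=w_{HF}(K)=1+\sum_k\left\lfloor\frac{(m_k-1)^2}{4}\right\rfloor.$$
\end{theorem}

Sto\v{s}i\'c proved that non-alternating torus knots are thick (cf. \cite{st1}), and he and Turner computed the homology of $T(3,q)$ (cf. \cite{st2,turner}). Sto\v{s}i\'c \cite{st2} and Tagami \cite{tag} gave lower bounds for the width of $T(p,pn)$, for even and odd $p$ respectively. Upper bounds for at most six strands come from diagrams found by Jin, Lowrance, Polston, and Zheng \cite{jlpz} and by Baader, Feller, Lewark, and Zentner \cite{bflz}. The closest result for arbitrarily many strands is Ren's vanishing theorem for $T(n,n)$ and $T(n,n+1)$ (cf. \cite{ren}). To our knowledge, the width of a general torus knot had not been determined.

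The new part of Theorem \ref{main} is the vanishing of the homology below the stated value of $\dmin$. The value of $\dmax$ is known, as it is for every positive knot. The knot Floer width can be extracted from work of Bodn\'ar and N\'emethi \cite{bn} or, for torus knots, of Feller and Krcatovich \cite{fk}. Dowlin's spectral sequence \cite{dow} then shows that our vanishing range is sharp.

One step, the estimate in Proposition \ref{grid}(2), is in the spirit of \cite{low}. There the diagonal grading of a state is written as a sum of local contributions. Its extreme values are followed one crossing at a time, and are matched with a count of circles that moves by one at each step. We follow a similar count for a diagram drawn on a torus, with two differences. The count of circles is corrected by a term that depends on their slope. Also, the knot of interest is a \emph{state} of the diagram. For $T(p,q)$ the diagram itself represents an unlink, and we estimate the homology of one state from that of the unlink and of the other states. Induction through smaller torus links is also the strategy of \cite{st2,ren}, where crossings of a braid diagram are resolved.

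Section \ref{widsec} sets up the diagonal grading for framed links and proves the estimate for a single state. Section \ref{curvesec} introduces the corrected circle count and describes how it changes from one state to the next. Section \ref{mainsec} proves a cabling theorem, deduces Theorem \ref{main}, and works out examples. Section \ref{recsec} gives a recursion for the width and treats torus links.

\section{Khovanov Width}
\label{widsec}

\subsection{States and the Khovanov Complex}

Let $D$ be an oriented link diagram with $n_+$ positive and $n_-$ negative crossings. A generator of the Khovanov complex $C(D)$ consists of an $A$- or $B$-smoothing at each crossing and a label $+$ or $-$ on each resulting circle. The smoothing that respects the orientation is $A$ at a positive crossing and $B$ at a negative one. If a generator has $a$ smoothings of type $A$ and $b$ of type $B$, and $e$ is the sum of its labels, then
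$$i=b-n_-,\qquad j=e+b+n_+-2n_-.$$
The differential turns one $A$ into a $B$ and preserves $j$. We have
\begin{equation}
\label{eta} \delta=\eta+\frac{n_+-n_-}{2},\qquad\text{where}\qquad \eta=e+\frac{a-b}{2}.
\end{equation}
The grading $\eta$ does not involve the orientation, and the differential lowers it by two. We grade $C(D)$ by $\eta$ and write $[r]$ for an upward shift by $r$. If $D_A$ and $D_B$ are the smoothings of $D$ at one crossing, there is an exact sequence of complexes
\begin{equation}
\label{ses} 0\to C(D_B)[-\tfrac12]\to C(D)\to C(D_A)[\tfrac12]\to 0.
\end{equation}

The reduced complex is spanned by the generators in which the circle through a base point is labeled $-$, with $j$ raised by one. The next two lemmas are known (cf. \cite{kh2,man,cks}). We include proofs that cover all the coefficients we use.

\begin{lemma}
\label{reduced} Let $L$ be a nonempty link. The least and greatest values of $\delta$ on $Kh(L;R)$ are $\dmin(L;R)-1$ and $\dmax(L;R)+1$.
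\end{lemma}

\begin{proof}
The reduced complex and its quotient give an exact sequence
$$\rKh^{i-1,j-1}\to\rKh^{i,j+1}\to Kh^{i,j}\to\rKh^{i,j-1}\to\rKh^{i+1,j+1}.$$
So $Kh$ vanishes outside the stated range. The first two groups lie on a common diagonal, and so do the last two. Choose a nonzero group $\rKh^{i,j+1}$ on the lowest diagonal with $i$ minimal. It injects into $Kh^{i,j}$. Likewise, $Kh^{i,j}$ surjects onto a nonzero group $\rKh^{i,j-1}$ on the highest diagonal with $i$ maximal.
\end{proof}

\begin{lemma}
\label{top} If $L$ has a connected positive diagram with $c$ crossings and $n$ Seifert circles, then $\dmax(L;R)=c-n+1$.
\end{lemma}

\begin{proof}
Let $D$ be any connected diagram with $c$ crossings whose all-$A$ smoothing has $n$ circles. We claim that the homology of $C(D)\otimes R$ vanishes for $\eta>c/2-n+2$. If every crossing is nugatory, then $D$ represents the unknot and $n=1+n_+$. The top value of $\eta$ is $1-(n_+-n_-)/2=c/2-n+2$. Otherwise, choose a crossing for which $D_A$ and $D_B$ are both connected. Their all-$A$ smoothings have $n$ and at least $n-1$ circles respectively. The claim follows from \eqref{ses} by induction on $c$.

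For positive $D$, the claim, \eqref{eta}, and Lemma \ref{reduced} give $\dmax\le c-n+1$. Now label every circle of the all-$A$ smoothing by $-$. This generator is a cycle, since each crossing joins two distinct Seifert circles. It is not a boundary, since the complex vanishes for $i<0$. Its reduced diagonal grading is $c-n+1$.
\end{proof}

\subsection{The Lowest Diagonal of a Framed Link}

For an oriented framed link $L$, let $\fr(L)$ be the linking number of $L$ with its push-off. This is the writhe of any diagram whose blackboard framing is the given one.

\begin{definition}
The \emph{lowest diagonal} of a framed link $L$ is
$$\ell(L)=\min\{\,j-2i \mid Kh^{i,j}(L;\Z)\neq0\,\}-\tfrac12\fr(L).$$
For the empty link, $\ell=0$.
\end{definition}

By \eqref{eta}, $\ell(L)$ is the least value of $\eta$ on the homology of such a diagram. Hence it does not depend on the orientation. Adding a split zero-framed unknot lowers $\ell$ by one. If the homology over a field is nonzero in bidegree $(i,j)$, then the integral homology is nonzero in bidegree $(i,j)$ or $(i+1,j)$. Lemma \ref{reduced} therefore gives
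\begin{equation}
\label{convert} \dmin(L;R)\ge \ell(L)+\tfrac12\fr(L)+1.
\end{equation}

\subsection{Estimating a Single State}

A set of \emph{marked crossings} of a framed link $L$ is a finite set $X$ of disjoint balls, in each of which $L$ is a standard crossing with the blackboard framing. For example, a link drawn on an oriented surface in $S^3$ is framed by the surface, and its crossings on that surface can be marked. A \emph{state} is a subset $s\subset X$. Let $L_s$ be the framed link obtained by $A$-smoothing the crossings in $s$ and $B$-smoothing the rest of $X$. In general $L_s$ is still knotted.

\begin{proposition}
\label{cube} Let $L$ be a framed link with $c$ marked crossings. Then
\begin{enumerate}
\item $\displaystyle \ell(L)\ge\min_s\big(\ell(L_s)+|s|\big)-\frac c2$, and
\item $\displaystyle \ell(L_\emptyset)\ge\min\Big\{\ell(L)+\frac c2,\ \min_{s\neq\emptyset}\big(\ell(L_s)+|s|-2\big)\Big\}$.
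\end{enumerate}
\end{proposition}

\begin{proof}
Move the marked balls into standard position along a plane and put the rest of $L$ in general position. After adding kinks outside the balls, we have a planar diagram $D$ that carries the framing of $L$ and has the marked crossings among its crossings. Smoothing them gives a diagram $D_s$ of the framed link $L_s$.

\textbf{(1)} The differential never increases the number of $A$-smoothings in $X$. Filter $C(D)$ by this number. The associated graded complex is $\bigoplus_s C(D_s)[\,|s|-c/2\,]$, and the inequality follows.

\textbf{(2)} The state $\emptyset$ gives a subcomplex $C(D_\emptyset)[-c/2]$. Let $Q$ be the quotient. By the same filtration, $H(Q)$ vanishes below degree $\min_{s\ne\emptyset}(\ell(L_s)+|s|)-c/2$. The subcomplex has a nonzero homology class in degree $x=\ell(L_\emptyset)-c/2$. Either this class survives in $H(C(D))$, so that $x\ge\ell(L)$, or it is the image of a nonzero class of $H(Q)$ of degree $x+2$.
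\end{proof}

\section{Curves on a Torus}
\label{curvesec}

\subsection{Odd Squares}

Write $\N=\{0,1,2,\dots\}$, and let $\epsilon(k)\in\{0,1\}$ be the residue of $k$ modulo two. For $(p,q)\in\N^2$, cut a $p\times q$ rectangle into squares by repeatedly removing a largest square from one end. There are no squares if $pq=0$. By induction, the side lengths satisfy
\begin{equation}
\label{sums} \sum_k m_k^2=pq,\qquad \sum_k m_k=p+q-\gcd(p,q),
\end{equation}
where $\gcd(0,0)=0$. Let $\omega(p,q)$ be the number of squares of odd side length. This function is symmetric, and
\begin{equation}
\label{omega} \omega(p,q)=\omega(p-q,q)+\epsilon(q)\quad(p\ge q),\qquad \omega(kp,kq)=\epsilon(k)\,\omega(p,q).
\end{equation}
Extend it to $\Z^2$ by $\omega(p,q)=\omega(|p|,|q|)$.

\begin{lemma}
\label{arith} If $x,y\in\N^2$ and $\det(x,y)=\pm1$, then $\omega(x+2y)=\omega(x)+2$.
\end{lemma}

\begin{proof}
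We induct on the sum of the four entries. If $x_1>x_2$ and $y_1<y_2$, then
$$\det(x,y)\ge(x_2+1)(y_1+1)-x_2y_1=1+x_2+y_1.$$
This forces $x=(1,0)$ and $y=(0,1)$, and indeed $\omega(1,2)=2=\omega(1,0)+2$. The case $x_1<x_2$, $y_1>y_2$ is symmetric.

In the remaining cases we may assume that $x_1\ge x_2$ and $y_1\ge y_2$. Apply the map $(a,b)\mapsto(a-b,b)$ to $x$ and $y$. It preserves the determinant and lowers the sum of the entries. By \eqref{omega}, it lowers both $\omega(x)$ and $\omega(x+2y)$ by $\epsilon(x_2)$.
\end{proof}

\subsection{The Weight of a Multicurve}

Let $T$ be a torus with a fixed identification $H_1(T)=\Z^2$. A \emph{multicurve} $M$ is a finite union of disjoint simple closed curves in $T$. Its essential components are parallel. Oriented coherently, they represent a class $(p,q)$, which we call the \emph{type} of $M$. We choose the sign so that $p\ge0$, and so that $q\ge0$ if $p=0$. There are $\gcd(p,q)$ essential components.

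\begin{definition}
The \emph{weight} of a multicurve $M$ of type $(p,q)$ with $n$ components is
$$\varphi(M)=n+\tfrac12\omega(p,q).$$
We write $\varphi(p,q)=\gcd(p,q)+\tfrac12\omega(p,q)$ for the weight when all components are essential.
\end{definition}

A \emph{band move} is surgery on $M$ along an embedded arc in $T$ that meets $M$ exactly in its endpoints. In the plane, such a move always changes the number of circles by one. On the torus it may change the slope instead, and the term $\omega$ accounts for this. Band moves of the second kind appear in work of Bredon and Wood \cite{brw}, and they are the pinch moves of Batson \cite{bat}.

\begin{lemma}
\label{band} Let $M'$ be obtained from $M$ by a band move along an arc $\gamma$.
\begin{enumerate}
\item If $\gamma$ joins two different components, then $\varphi(M')=\varphi(M)-1$.
\item If $\gamma$ meets one component twice from the same side, then $\varphi(M')=\varphi(M)+1$.
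\item Suppose $\gamma$ meets one component from opposite sides. If the types of $M$ and $M'$ are $(1,1)$ and $(1,-1)$ in some order, then $\varphi(M')=\varphi(M)$. Otherwise the weights differ by one, and the multicurve whose type $(p,q)$ has larger $|p|+|q|$ has larger weight.
\end{enumerate}
In particular, $|\varphi(M')-\varphi(M)|\le1$.
\end{lemma}

\begin{proof}
\textbf{(1)} The two components merge. If at most one of them is essential, the type does not change. If both are essential, the merged curve represents zero or twice a primitive class. Since it is simple, it represents zero. The type then changes from $ku$ to $(k-2)u$ with $u$ primitive, and $\omega$ is unchanged by \eqref{omega}.

\textbf{(2)} The component splits in two, so this move is the inverse of a move as in (1).

\textbf{(3)} Let $C$ be the component. The arc $\gamma$ and the two arcs into which it divides $C$ form two closed curves. Orient them so that their classes satisfy $v+v'=[C]$. Each meets a parallel copy of $C$ once, so $\det(v,v')=\pm1$. The other components of $M$ miss both curves and are therefore inessential. The move replaces $C$, of class $u=v+v'$, by a single curve of class $u'=v-v'$. Thus the number of components is unchanged, $u\equiv u'\pmod 2$, and $\det(u,u')=\pm2$.

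If the products $u_1u_2$ and $u_1'u_2'$ are nonzero and of opposite signs, then $|u_1u_2'|+|u_2u_1'|=2$. All four entries are then $\pm1$, which is the exceptional case. Otherwise, after changing signs and reflecting if necessary, we may assume $u,u'\in\N^2$. The integer vector $(u-u')/2$ cannot have one positive and one negative entry, since that would give $|\det(u,u')|\ge4$. Hence $\{u,u'\}=\{x,x+2y\}$ with $x,y\in\N^2$ and $\det(x,y)=\pm1$. Now apply Lemma \ref{arith}.
\end{proof}

\subsection{States of a Grid}
\label{gridsec}

Fix $p,q\ge1$, and identify $T$ with $\mathbb{R}^2/(q\Z\times p\Z)$. The horizontal lines at integer heights give $p$ curves of class $(1,0)$, and the vertical integer lines give $q$ curves of class $(0,1)$. Orient them east and north. They form a \emph{grid} with $pq$ vertices.

For a set $s$ of vertices, let $M_s$ be the multicurve obtained by smoothing against the orientation at the vertices in $s$, and with the orientation at all others. Every component of $M_\emptyset$ moves only east and north. So $M_\emptyset$ has type $(p,q)$ and no inessential components. Adding a vertex to $s$ changes $M_s$ by a band move.

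\begin{proposition}
\label{grid} Let $s\ne\emptyset$, and suppose that $M_s$ has type $(p',q')$ and $t$ inessential components.
\begin{enumerate}
\item We have $p'\le p$, $|q'|\le q$, $p'\equiv p\pmod2$, and $(p',q')\neq(p,q)$.
\item If $q'\ge0$, then $\varphi(M_s)\le\varphi(p,q)+|s|-2$.
\item We have $|s|\ge t+\tfrac12|p'q-pq'|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Orient the essential components so that they represent $(p',q')$, and orient the others arbitrarily.

\textbf{(1)} A vertical circle between two grid lines meets $M_s$ in $p$ points, and its algebraic intersection with $M_s$ is $p'$. Similarly, a horizontal circle between two grid lines has $q$ intersection points and algebraic intersection $q'$. This proves the first three statements. If $(p',q')=(p,q)$, then all these intersections are positive. Every edge of the grid is then traversed east or north, so $s=\emptyset$.

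\textbf{(2)} If $p=q=1$, the only nonempty state has type $(1,-1)$, and there is nothing to prove. Otherwise choose $x\in s$. The two strands of $M_\emptyset$ at $x$ are parallel and point the same way. The arc of the band move from $M_\emptyset$ to $M_{\{x\}}$ therefore runs from the left side of one strand to the right side of the other. So case (1) or case (3) of Lemma \ref{band} applies. In the latter case, part (1) above shows that the entries of the type do not grow in absolute value. Either way, $\varphi(M_{\{x\}})=\varphi(p,q)-1$. Each of the remaining $|s|-1$ band moves raises the weight by at most one.

\textbf{(3)} View each component as a closed lattice path that turns at every vertex. Call east and north steps \emph{forward}, and west and south steps \emph{backward}. Call a turn a \emph{reversal} if it joins a forward and a backward step. There are two reversals at each vertex in $s$ and none elsewhere, so there are $2|s|$ in all.

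An inessential component has total displacement zero. It has steps of both kinds, and hence at least two reversals. Next give east and south steps the value $1$, and west and north steps the value $-1$. The values along the essential components add up to the horizontal displacement minus the vertical displacement, which is $p'q-pq'$. The values of the two steps at a turn add up to $\pm2$ at a reversal, and to $0$ otherwise. Summing over turns counts each step twice. So the essential components have at least $|p'q-pq'|$ reversals.
\end{proof}

\section{Khovanov width and knot Floer width}
\label{mainsec}

\subsection{Cables}

Let $J$ be a framed knot, and let $T$ be the boundary of a tubular neighborhood of $J$. Identify $H_1(T)$ with $\Z^2$ so that $(1,0)$ is the framing longitude and $(0,1)$ is the meridian that links $J$ positively. Let $J(p,q)$ be the multicurve of type $(p,q)$ with no inessential components, viewed as a link in $S^3$ and framed by $T$. When its components are oriented coherently,
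\begin{equation}
\label{framing} \fr(J(p,q))=p^2\fr(J)+pq.
\end{equation}
The link $J(k,0)$ consists of $k$ parallel copies of $J$, and $J(0,k)$ is a zero-framed unlink. Inessential components of a multicurve in $T$ are split zero-framed unknots in $S^3$.

\begin{definition}
Let $\alpha$ be a real number. A framed knot $J$ is \emph{$\alpha$-admissible} if
$$\ell(J(k,0))\ge-k-\alpha\,\epsilon(k)\qquad\text{for all }k\ge0.$$
\end{definition}

The zero-framed unknot is $0$-admissible. We will show that admissibility passes to positive cables. States of a grid may have negative slope, so we first need a rough estimate for negative cables.

\begin{lemma}
\label{negative} If $J$ is $\alpha$-admissible and $p,r\ge1$, then
$$\ell(J(p,-r))\ge-p+r-\frac{pr}{2}-\alpha\,\epsilon(p).$$
\end{lemma}

\begin{proof}
Draw $J(p,-r)$ on the annulus that defines the framing of $J$, as the closure of the braid $(\sigma_1\cdots\sigma_{p-1})^{-r}$. Let $L$ be this link framed by the annulus, and mark its $c=(p-1)r$ crossings. Since $\fr(L)=p^2\fr(J)-c$, equation \eqref{framing} gives $\ell(J(p,-r))=\ell(L)+r/2$.

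The crossings are negative, so $L_\emptyset=J(p,0)$. A state $L_s$ consists of $k$ essential and $t$ inessential circles in the annulus, where $k\equiv p\pmod 2$ and $k+t\le p+|s|$. Hence
$$\ell(L_s)+|s|=\ell(J(k,0))-t+|s|\ge-p-\alpha\,\epsilon(p).$$
Proposition \ref{cube}(1) gives $\ell(L)\ge-p-\alpha\,\epsilon(p)-(p-1)r/2$, and the lemma follows.
\end{proof}

\begin{theorem}
\label{cable} Let $J$ be $\alpha$-admissible. Then for all $p,q\ge0$,
$$\ell(J(p,q))\ge-\varphi(p,q)-\alpha\,\epsilon(p).$$
In particular, if $p$ and $q$ are positive and coprime, then $J(p,q)$ is $\alpha'$-admissible for $\alpha'=\alpha\,\epsilon(p)+\tfrac12\omega(p,q)$.
\end{theorem}

\begin{proof}
We induct on $p+q$. For $q=0$ the inequality is the hypothesis. For $p=0$ both sides equal $-q$. Assume $p,q\ge1$.

Draw the grid of Section \ref{gridsec} on $T$. Push its $p$ longitudes slightly out of the tubular neighborhood and its $q$ meridians slightly into it. This gives a link $L$, framed by $T$, with $pq$ marked crossings. The meridians bound disjoint disks that miss the longitudes. So $L$ is the split union of $J(p,0)$ and $q$ zero-framed unknots.

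All the marked crossings have the same sign. Smoothing them with the orientation gives $J(p,q)$, and by \eqref{framing} this raises $\fr$ by $pq$. The crossings are therefore negative, and their oriented smoothings are $B$-smoothings. Thus $L_s$ is the multicurve $M_s$, and $L_\emptyset=J(p,q)$. It remains to check that each term on the right of Proposition \ref{cube}(2) is at least $-\varphi(p,q)-\alpha\,\epsilon(p)$.

\medskip
\noindent\emph{The link $L$.} By admissibility and \eqref{sums},
\begin{align*}
\ell(L)+\frac{pq}{2}+\alpha\,\epsilon(p)&\ge\frac{pq}{2}-p-q\\
&=-\varphi(p,q)+\sum_k\left(\left\lceil\frac{m_k^2}{2}\right\rceil-m_k\right).
\end{align*}
Every term of the last sum is nonnegative.

\medskip
\noindent\emph{States of nonnegative slope.} Let $s\neq\emptyset$, and suppose that $M_s$ has type $(p',q')$ with $q'\ge0$ and has $t$ inessential components. By Proposition \ref{grid}(1), $p'+q'<p+q$ and $\epsilon(p')=\epsilon(p)$. The inductive hypothesis gives
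$$\ell(L_s)=\ell(J(p',q'))-t\ge-\varphi(M_s)-\alpha\,\epsilon(p).$$
By Proposition \ref{grid}(2), $\ell(L_s)+|s|-2\ge-\varphi(p,q)-\alpha\,\epsilon(p)$.

\medskip
\noindent\emph{States of negative slope.} Suppose that $M_s$ has type $(p',-r)$ with $p',r\ge1$ and has $t$ inessential components. Again $p'\le p$ and $\epsilon(p')=\epsilon(p)$. Lemma \ref{negative} and Proposition \ref{grid}(3) give
\begin{align*}
\ell(L_s)+|s|-2+\alpha\,\epsilon(p)&\ge\Big(-t-p'+r-\frac{p'r}{2}\Big)+\Big(t+\frac{p'q+pr}{2}\Big)-2\\
&=\frac{p'(q-2)}{2}+\frac{r(p-p')}{2}+r-2.
\end{align*}
If $q\ge2$, this is at least $-1\ge-\varphi(p,q)$. If $q=1$, it is at least $-p/2-1=-\varphi(p,1)$. This completes the induction.

\medskip
For the last statement, note that $k$ parallel copies of the framed knot $J(p,q)$ form the framed link $J(kp,kq)$. By \eqref{omega}, $\varphi(kp,kq)+\alpha\,\epsilon(kp)=k+\alpha'\epsilon(k)$.
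\end{proof}

\subsection{Algebraic Knots}

We recall some classical facts (cf. \cite{bk,en}). A singular branch of a plane curve has Newton pairs $(p_1,q_1),\dots,(p_r,q_r)$, each a pair of coprime positive integers. Its link $K$ is an iterated cable of the unknot. In the Seifert framing, the cabling coefficients are $(p_k,a_k)$, where
$$a_1=q_1,\qquad a_k=q_k+p_kp_{k-1}a_{k-1}.$$
Put $e_k=p_{k+1}\cdots p_r$, with $e_r=1$. The multiplicity sequence lists the multiplicities of the branch and of its strict transforms under successive blow-ups. It consists of the side lengths of the squares of the $r$ rectangles $e_kp_k\times e_kq_k$. Conventions differ on the number of trailing $1$'s, which do not affect Theorem \ref{main}. Finally, $K$ is the closure of a positive braid, and its genus $g$ satisfies $2g=\sum m_k(m_k-1)$.

\begin{proposition}
\label{vanish} Let $K$ be an algebraic knot with multiplicity sequence $m_1,\dots,m_N$. Then $\dmin(K;R)\ge\sum\lfloor m_k^2/2\rfloor$.
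\end{proposition}

\begin{proof}
Let $J_0$ be the zero-framed unknot, and set $J_k=J_{k-1}(p_k,q_k)$. By \eqref{framing} and induction, $J_k$ is the $(p_k,a_k)$ cable of $J_{k-1}$ in the Seifert framing, and $\fr(J_k)=p_ka_k$. So $J_r$ is $K$ with a framing. By \eqref{framing} and \eqref{sums},
$$\fr(J_r)=\sum_{k=1}^r e_k^2p_kq_k=\sum_{k=1}^N m_k^2.$$
Applying Theorem \ref{cable} $r$ times shows that $J_r$ is $\alpha$-admissible for
$$\alpha=\frac12\sum_{k=1}^r\epsilon(e_k)\,\omega(p_k,q_k)=\frac12\sum_{k=1}^N\epsilon(m_k).$$
In particular $\ell(J_r)\ge-1-\alpha$. Now \eqref{convert} gives $\dmin(K;R)\ge\frac12\sum(m_k^2-\epsilon(m_k))$.
\end{proof}

To show that this bound is attained we use knot Floer homology. Let $C$ be the branch. For $f\in\mathbb{C}\{x,y\}$, let $v(f)$ be the order of vanishing of $f$ along a primitive parametrization of $C$. The finite values of $v$ form a semigroup $\Gamma\subset\N$ with finite complement. Let $\rho_C(n)$ be the number of elements of $\Gamma$ less than $n$. Equivalently, $\rho_C(n)$ is the codimension of $\{f\mid v(f)\ge n\}$ in $\mathbb{C}\{x,y\}$. We quote two results.

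\begin{enumerate}
\item[(F1)] The Alexander polynomial of $K$ is $(1-t)\sum_{n\in\Gamma}t^n$ (cf. \cite{cdg}), and $K$ is an L-space knot (cf. \cite{hed}). By Ozsv\'ath and Szab\'o's description of such knots \cite{os}, $\widehat{HFK}(K)$ is free, and each $n\in\Gamma$ with $n-1\notin\Gamma$ gives a generator with $A=g-n$ and $M=-2\rho_C(n)$.
\item[(F2)] For every knot $K$ there is a spectral sequence from $\rKh(K;\Q)$ to the rational knot Floer homology $\widehat{HFK}$ of the mirror of $K$, and it respects the relative diagonal gradings (cf. \cite{dow}). So the width of $\widehat{HFK}(K;\Q)$ is at most $w_{Kh}(K;\Q)$.
\end{enumerate}

The next lemma also follows from \cite{bn}. The inequality we need has a short direct proof.

\begin{lemma}
\label{floer} The width of $\widehat{HFK}(K;\Q)$ is at least $1+\sum\lfloor(m_k-1)^2/4\rfloor$.
\end{lemma}

\begin{proof}
Let $E(C)=\max_{n\ge0}\,(n-2\rho_C(n))$. From $n$ to $n+1$, the quantity $n-2\rho_C(n)$ falls by one if $n\in\Gamma$ and rises by one otherwise. So the maximum occurs at some $n\in\Gamma$ with $n-1\notin\Gamma$. By (F1), the generator for this $n$ has $A-M=g-E(C)$, and the generator for $0$ has $A-M=g$. The width is thus at least $1+E(C)$.

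Suppose $C$ has multiplicity $m\ge2$, and let $C'$ be its strict transform. Choose coordinates with $v(x)=m<v(y)$, so that $C'$ passes through the origin of the chart $(x,z)$ with $y=xz$. For $h\ge0$, the series $f$ with no terms of degree less than $h$ form a subspace of codimension $h(h+1)/2$. On this subspace, $f\mapsto f(x,xz)/x^h$ is a linear map to $\mathbb{C}\{x,z\}$, and the image of $f$ vanishes to order $v(f)-hm$ along $C'$. Therefore
$$\rho_C(n+hm)\le\frac{h(h+1)}{2}+\rho_{C'}(n)$$
for all $n\ge0$, and so $E(C)\ge E(C')+h(m-1-h)$. For $h=\lfloor(m-1)/2\rfloor$, the last term is $\lfloor(m-1)^2/4\rfloor$. A smooth branch has $E=0$, and the lemma follows by induction on the number of blow-ups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{top} to a positive braid diagram of $K$. Since Seifert's algorithm realizes the genus for such a diagram, $\dmax(K;R)=2g=\sum m_k(m_k-1)$. For every positive integer $m$,
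$$m(m-1)-\left\lfloor\frac{m^2}{2}\right\rfloor=2\left\lfloor\frac{(m-1)^2}{4}\right\rfloor.$$
Put $W=1+\sum\lfloor(m_k-1)^2/4\rfloor$. Proposition \ref{vanish} now gives $w_{Kh}(K;R)\le W$. By Lemma \ref{floer}, (F1), and (F2),
$$W\le w_{HF}(K)\le w_{Kh}(K;\Q)\le W.$$
So equality holds in Proposition \ref{vanish} over $\Q$. The integral reduced homology then has a nonzero free summand on that diagonal, and equality holds for every $R$.
\end{proof}

We illustrate the argument with the knot $8_{19}=T(3,4)$. The squares have sides $3,1,1,1$, so $\omega(3,4)=4$ and $\varphi(3,4)=3$. The grid has twelve crossings and represents the unlink of seven components. This link contributes $-7+6=-1$ to Proposition \ref{cube}(2). A state with one $A$-smoothing is a curve of type $(1,2)$, which is an unknot with framing $2$. It contributes $-2+1-2=-3$, and the proof of Theorem \ref{cable} shows that no state contributes less. By \eqref{convert}, $\dmin\ge-3+6+1=4$. Since $\dmax=6$, the width is at most two. Table \ref{tab1} lists further values given by Theorem \ref{main}.

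\begin{table}[h]
\caption{Extreme diagonals and width of some algebraic knots.}
\label{tab1}
\begin{tabular}{|c||c|c|c|c|}
\hline
Knot & Multiplicities & $\dmin$ & $\dmax$ & Width\\
\hline\hline
$T(3,4)$ & $3,1,1,1$ & 4 & 6 & 2\\
\hline
$T(5,7)$ & $5,2,2,1,1$ & 16 & 24 & 5\\
\hline
$T(7,10)$ & $7,3,3,1,1,1$ & 32 & 54 & 12\\
\hline
$T(13,21)$ & $13,8,5,3,2,1,1$ & 134 & 240 & 54\\
\hline
$(2,13)$ cable of $T(2,3)$ & $4,2,2,1,1$ & 12 & 16 & 3\\
\hline
\end{tabular}
\end{table}

\section{A recursion for width and a bound for torus links}
\label{recsec}

Adding a full twist to $T(p,q)$ adds one square to its rectangle. This gives a recursion with base case $w_{Kh}(T(p,1))=1$.

\begin{corollary}
\label{rec} For coprime positive integers $p$ and $q$,
$$w_{Kh}(T(p,q+p))=w_{Kh}(T(p,q))+\left\lfloor\frac{(p-1)^2}{4}\right\rfloor$$
and
$$w_{Kh}(T(p,q))=\frac{(p-2)(q-2)+\omega(p,q)+2}{4}.$$
In particular, $w_{Kh}(T(p,q))/pq\to1/4$ as $\min(p,q)\to\infty$.
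\end{corollary}

\begin{proof}
The first formula is immediate from Theorem \ref{torus}. For the second, use $4\lfloor(m-1)^2/4\rfloor=m^2-2m+\epsilon(m)$ and \eqref{sums}. The limit follows because $0\le\omega(p,q)<p+q$.
\end{proof}

The inequality in Theorem \ref{cable} does not require $p$ and $q$ to be coprime, so it also applies to torus links. To test its sharpness we use the Rasmussen invariant $s$ of an oriented link. By its definition, $Kh^{0,s(L)-1}(L;\Q)\neq0$ (cf. \cite{bw}). Let $d=\gcd(p,q)$, and orient $a$ components of $T(p,q)$ one way and the other $b=d-a$ the opposite way. Ren \cite{ren} proved that the resulting link has
\begin{equation}
\label{ren} s=\Big(\frac pd\,|a-b|-1\Big)\Big(\frac qd\,|a-b|-1\Big)-2\min(a,b).
\end{equation}

\begin{theorem}
\label{links} Let $1\le p\le q$, let $d=\gcd(p,q)$, and let $m_1,\dots,m_N$ be the sides of the squares of the $p\times q$ rectangle. Then
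$$w_{Kh}(T(p,q);R)\le1+\sum_k\left\lfloor\frac{(m_k-1)^2}{4}\right\rfloor.$$
Equality holds if $d=1$, if $d$ is even, or if $p$ divides $q$.
\end{theorem}

\begin{proof}
Orient $T(p,q)$ coherently and frame it by the torus. Theorem \ref{cable}, applied to the zero-framed unknot, gives $\ell(T(p,q))\ge-\varphi(p,q)$. By \eqref{convert} and \eqref{sums},
$$\dmin\ge\sum_k\left\lfloor\frac{m_k^2}{2}\right\rfloor-d+1.$$
By Lemma \ref{top} and \eqref{sums},
$$\dmax=(p-1)(q-1)=\sum_k m_k(m_k-1)-d+1.$$
This proves the inequality. Equality holds as soon as the rational homology is nonzero in degree $\eta=-\varphi(p,q)$. We may check this with any orientation, since $\eta$ does not depend on it.

The case $d=1$ is Theorem \ref{torus}. If $d$ is even, take $a=b$ in \eqref{ren}. Then $s=1-d$ and $\fr=0$, so there is a class with $\eta=-d=-\varphi(p,q)$. If $d=p$ is odd, take $a=b+1$. Then $s=1-d$ and $\fr=q/p=\omega(p,q)$, so there is a class with $\eta=-d-\frac12\omega(p,q)=-\varphi(p,q)$.
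\end{proof}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item By Lemma \ref{reduced}, the unreduced homology of $T(p,pn)$ has width exactly $n\lfloor(p-1)^2/4\rfloor+2$. So the lower bounds of Sto\v{s}i\'c and Tagami are sharp.
\item If $d$ is odd and $1<d<p$, we have proved only the upper bound in Theorem \ref{links}.
\item On algebraic knots, Khovanov width and knot Floer width give the same lower bound for the Turaev genus. Our upper bound does not come from a planar diagram of the knot, and it does not determine the Turaev genus of $T(p,q)$.
\end{enumerate}

\end{document}
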